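\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd,hyperref}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}

\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\R}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\oB}{\mathrm{B}}\newcommand{\oH}{\mathrm{H}}
\newcommand{\Top}{\mathrm{Top}}\newcommand{\BTop}{\mathrm{BTop}}
\newcommand{\BSTop}{\mathrm{BSTop}}\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BDiff}{\mathrm{BDiff}}\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\BAut}{\mathrm{BAut}}
\newcommand{\Emb}{\mathrm{Emb}}\newcommand{\Map}{\mathrm{Map}}
\newcommand{\St}{\mathrm{St}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Pro}{\mathrm{Pro}}\newcommand{\fib}{\mathrm{fib}}
\newcommand{\id}{\mathrm{id}}\newcommand{\inc}{\mathrm{inc}}
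\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem*{nconvention}{Convention}
\theoremstyle{remark}\newtheorem*{nrem}{Remark}

\begin{document}

\title[A rational section for Euclidean bundles]{Pontryagin--Weiss classes and a rational section of the stabilisation map for Euclidean bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stabilisation map $\BSTop(d)\to\BSTop$ has a rational section for all $d\ge5$. This deloops a theorem of Krannich and Kupers and extends it to dimension five. No section exists for $d\le3$, and the case $d=4$ remains open. We apply the result to realise prescribed Pontryagin classes by $\R^5$-bundles and to obtain a rational Burghelea--Lashof splitting without looping. The main step is to show that the $3$-connected cover of a rational version of $\Aut(E_5)/\Top(5)$ is a product of Eilenberg--MacLane spaces.
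\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Oriented fibre bundles with fibre $\R^d$ are classified by the space $\BSTop(d)$, and their stable classes by $\BSTop$. The topological Pontryagin classes identify the rationalisation of the latter with $\prod_{i\ge1}K(\Q,4i)$. To ask which Pontryagin classes occur in a fixed fibre dimension is thus to ask how much of this product lifts to $\BSTop(d)_\Q$. We show that all of it does as soon as $d\ge5$. We first state this result and two applications, and then explain the structure theorem behind it.

\subsection*{The rational section}
The class $p_i$ of a vector bundle of rank $d$ is zero for $2i>d$. Weiss \cite{Weiss} discovered that this fails for $\R^d$-bundles, even over spheres, for a range of pairs $(d,i)$. Two later theorems cover all $i$, both for $d\ge6$. Galatius and Randal-Williams \cite[Theorem 1.1, Corollary 1.2]{GRW} proved that the $p_i$ are algebraically independent in $\oH^*(\BTop(d);\Q)$. Krannich and Kupers \cite[Theorem A, Corollary B]{KK} proved that each $p_i$ is nonzero on some bundle over $S^{4i}$, or equivalently that the stabilisation map has a rational section after looping. They note that neither statement implies the other, and leave open whether there is a section before looping. There is one, and it already exists one dimension lower.

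\begin{bigthm}\label{thm:section}
For all $d\ge5$, the stabilisation map $\BSTop(d)_\Q\to\BSTop_\Q$ admits a section.
\end{bigthm}

\begin{nrem}\
\begin{enumerate}
\item Theorem \ref{thm:section} implies both of the statements above. To our knowledge it is new for every $d$, and for $d=5$ so are these two consequences. For $d=4,5$, algebraic independence was known in $\oH^*(\BTop(d);\Z)\otimes\Q$ \cite[Theorem 1.5]{GRW}, which is weaker in the absence of finiteness results. The theorems of \cite{GRW} also include the Euler class, which we do not treat.
\item For $d\le3$ there is no section, because $\BSTop(d)\simeq\BSO(d)$ \cite{Hatcher}. This leaves only $d=4$, which we do not settle. Our proof uses the convergence of embedding calculus for handles of index $2$, and this needs dimension at least $5$.
\end{enumerate}
\end{nrem}

\subsection*{Application I: Realising Pontryagin classes}
Up to a common multiple, the Pontryagin classes of an $\R^5$-bundle can be prescribed freely, over any finite-dimensional base.

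\begin{bigcor}\label{cor:bundles}
For every $m$ there is an $n\ge1$ with the following property. Given a CW complex $Z$ of dimension at most $m$ and classes $c_i\in\oH^{4i}(Z;\Z)$ for $i\ge1$, there is an oriented fibre bundle over $Z$ with fibre $\R^5$ such that $p_i=n\cdot c_i\in\oH^{4i}(Z;\Q)$ for all $i$.
\end{bigcor}

The case $Z=S^{4i}$ extends \cite[Theorem A]{KK} to $d=5$. We can similarly extend Corollary C loc.\,cit.\ to the $5$-disc. Let $E$ be the characteristic class of oriented $S^4$-fibrations that agrees with $p_2$ on $\BSO(5)$ \cite[Section 1.2.2]{KRW}. The classes $p_2-E,p_3,p_4,\dots$ vanish on $\BSO(5)$, so they transgress to $\Top(5)/\mathrm{O}(5)$. Via Morlet's equivalence $\BDiff_\partial(D^5)\simeq\Omega^5_0\Top(5)/\mathrm{O}(5)$ \cite[V.3.4]{KS}, they define the map in the following statement.

\begin{bigcor}\label{cor:discs}
The map $\BDiff_\partial(D^5)\to\prod_{i\ge2}K(\Q,4i-6)$ is surjective on rational homotopy groups.
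\end{bigcor}

\subsection*{Application II: An unlooped Burghelea--Lashof splitting}
Burghelea and Lashof \cite{BL} split the passage from fibre bundles to block bundles in a range of degrees, after looping and away from $2$. Krannich and Kupers removed the range rationally, for $d\ge13$ and still after looping \cite[Theorem D]{KK}. Under additional hypotheses on the manifold they could lower the dimension to $8$ or avoid the looping (Theorem 6.10 loc.\,cit.). With Theorem \ref{thm:section} as input, their argument needs no such hypotheses.

\begin{bigthm}\label{thm:splitting}
Let $M$ be a compact smoothable manifold of dimension $d\ge7$ such that $M$ and $\partial M$ are $2$-connected. Then the following rationalised map of identity components admits a section:
\[
\big(\Aut_\partial(M)/\Homeo_\partial(M)\big)_{\id,\Q}\lra\big(\Aut_\partial(M)/\widetilde{\Homeo}_\partial(M)\big)_{\id,\Q}.
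\]
\end{bigthm}

\subsection*{The structure theorem}
Let $\Aut_{\le k}(E_5)$ be the derived automorphism group of the operad of little $5$-discs, truncated to arities at most $k$, and let $\Aut^\id_{\le k}(E_5)$ be its identity component. The group $\Top(5)$ acts on this operad. Writing $\tau_{\ge4}$ for the $3$-connected cover, we set
\[
F:=\tau_{\ge4}\,\fib\big(\BSTop(5)_\Q\lra\textstyle\lim_k\BAut^\id_{\le k}(E_5)_\Q\big).
\]
Theorem \ref{thm:section} is an immediate consequence of the following description of this space.

\begin{bigthm}\label{thm:structure}
The space $F$ is a product of rational Eilenberg--MacLane spaces, and the map $F\to\BSTop_\Q$ is surjective on homotopy groups.
\end{bigthm}

The proof has a geometric and an algebraic half. In the first we show that every family of maps $S^2\vee S^3\to F$ extends over the top cell of $S^2\times S^3$, in such a way that it becomes, rationally, the vertical tangent bundle of a fibre homotopically trivial manifold bundle (Sections \ref{sec:structure-spaces} and \ref{sec:realisation}). The essential point is that the extension again takes values in $F$. In the second half we show that this property rules out any nonlinear term of lowest order, both in a $k$-invariant of $F$ and, by the signature theorem, in a Hirzebruch class $\cL_i$ (Section \ref{sec:linearity}). Hence the $k$-invariants vanish, and each $\cL_i$ is either zero on $F$ or detected on a sphere. It is not zero, since $\BSO(3)$ maps to $F$.

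\begin{nrem}We build on the following earlier work.
\begin{enumerate}
\item The idea of combining embedding calculus with the decomposable terms of $\cL_i$ is due to Weiss \cite{Weiss}. Changing a vertical tangent bundle while keeping the underlying fibration fixed is the theme of \cite{KK}, where it is also applied to products of two spheres. The map $\BSO(3)\to F$ comes from Theorem G loc.\,cit.
\item The embedding calculus we use is that of \cite{KKop}. Theorem \ref{thm:two-type} is a version for towers of a special case of the tangential $2$-type invariance in \cite[Theorem A]{KKDisc}, and is modelled on that result. The version for towers is what allows us to rationalise in dimension five.
\item Krannich and Kupers proved that $\Omega^{d+1}(\Aut(E_d)/\Top(d))$ is an infinite loop space for $d\ge6$ \cite{KKDisc}. The first part of Theorem \ref{thm:structure} is an unlooped rational relative of this result.
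\item Unlike the proofs in \cite{Weiss,KK}, ours does not use the stable homology of moduli spaces of manifolds. The pullback decomposition of \cite{KK} only enters in Theorem \ref{thm:splitting}.
\end{enumerate}
\end{nrem}

\section{Preliminaries}

\begin{nconvention}
Categories are $\infty$-categories and $\cS$ is the category of spaces, so limits, fibres and quotients are homotopy invariant. Embeddings are topological. Cohomology has rational coefficients unless others are displayed. A subscript $0$ on a mapping space denotes the component of the constant map.
\end{nconvention}

\subsection{Rationalisation}\label{sec:rat}
As in \cite[Section 2.1]{KK}, we write $(-)_\Q$ for Bousfield--Kan $\Q$-completion. This functor preserves finite products and the connectivity of maps, and is the usual rationalisation on nilpotent spaces \cite[I.7.2, IV.5.1, V.3.1]{BK}. If $K$ is a finite complex and $Z$ is simply connected, then $\Map(K,Z)_0$ is nilpotent with rationalisation $\Map(K,Z_\Q)_0$ (V.5.1 loc.\,cit.).

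\subsection{Towers}
A \emph{tower} $Z_\bullet$ is a sequence $\cdots\to Z_2\to Z_1$, and a single object is regarded as a constant tower. We use three notions for a map of towers $f\colon Y_\bullet\to Z_\bullet$.

A map of towers of sets is a \emph{pro-bijection} if it is an isomorphism of pro-sets. Explicitly, for each $k$ there is a $k'\ge k$ such that the image of $Z_{k'}$ in $Z_k$ is contained in the image of $f_k$, and any two elements of $Y_{k'}$ identified by $f_{k'}$ become equal in $Y_k$. A map of towers of pointed spaces is a \emph{pro-$\pi_*$-isomorphism} if it induces a pro-bijection on $\pi_i$ for all $i\ge0$. A map of towers of spaces is a \emph{pro-equivalence} if each Postnikov truncation $\tau_{\le n}f$ is an equivalence in $\Pro(\cS)$. This holds for instance if the connectivity of $f_k$ tends to infinity. All three classes have the two-out-of-three property.

\begin{lem}\label{lem:towers}\
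\begin{enumerate}
\item Pro-equivalences are closed under finite limits. In particular, a pointed pro-equivalence is a pro-$\pi_*$-isomorphism.
\item Let $f_{k,m}$ be a map of diagrams that are towers in both $k$ and $m$. If $f_{\bullet,m}$ is a pro-equivalence for each $m$, then so is the diagonal $(f_{k,k})_k$.
\item A pro-$\pi_*$-isomorphism $f\colon Y_\bullet\to Z_\bullet$ of towers of pointed connected spaces induces an equivalence $\lim_k(Y_k)_\Q\to\lim_k(Z_k)_\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
The $n$-truncation of a pullback is unchanged if the three spaces are first replaced by their $(n+1)$-truncations, and pullbacks of towers are pullbacks in $\Pro(\cS)$. This proves (i), as $\pi_i=\tau_{\le0}\Omega^i$. For (ii), the diagonal is cofinal, so $(\tau_{\le n}f_{k,k})_k$ is the limit in $\Pro(\cS)$ over $m$ of the equivalences $\tau_{\le n}f_{\bullet,m}$.

In the situation of (iii), each $\tau_{\le n}f$ is an isomorphism of pro-objects in the pointed homotopy category \cite[Corollary 4.4]{AM}, and hence so is $(\tau_{\le n}f)_\Q$. Since rationalisation preserves connectivity, $f_\Q$ is a pro-$\pi_*$-isomorphism. It therefore induces an equivalence on limits \cite[III.3.1]{BK}.
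\end{proof}

\subsection{Embedding calculus}\label{sec:calculus}
For a closed $4$-manifold $P$, let $\cM(P)$ be the category of possibly noncompact topological $5$-manifolds with boundary $P$ and spaces $\Emb_\partial(-,-)$ of embeddings fixing $P$. Section 5 of \cite{KKop} constructs towers of categories and functors
\[
\cM(P)\lra\cC_\bullet(P)\lra\cC^p_\bullet(P),
\]
called \emph{topological} and \emph{particle embedding calculus} (see also \cite[Sections 4.3--4.4]{KK}). We write $E_W$ for the image of $W$ in $\cC_k(P)$, and denote the induced maps on mapping spaces by
\[
\Emb_\partial(W,N)\lra T_k\Emb_\partial(W,N)\lra T_k\Emb^p_\partial(W,N).
\]
For $P=\varnothing$, the object $E_W$ is the presheaf $\Emb(-,W)$ on disjoint unions of at most $k$ copies of $\R^5$. In general it is this presheaf as a module over that of $P\times\R$. The collar $P\times[0,1)$ is initial in all these categories. Gluing on a bordism induces compatible functors between them, because they are mapping categories of double categories.

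Put $A_k:=\BAut_{\le k}(E_5)$. We use the following five facts from \cite{KKop}.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} If $W$ is the disjoint union of $P\times[0,1)$ and at most $k$ copies of $\R^5$, then $\Emb_\partial(W,N)\to T_k\Emb_\partial(W,N)$ is an equivalence.
\item\label{E2} Let $C_0,\dots,C_m\subset W$ be pairwise disjoint closed subsets that miss $P$, with $m\ge k$, and put $C_J=\bigcup_{j\in J}C_j$. Then restriction gives an equivalence
\[T_k\Emb_\partial(W,N)\simeq\textstyle\lim_{\varnothing\ne J\subseteq\{0,\dots,m\}}T_k\Emb_\partial(W\setminus C_J,N).\]
\item\label{E3} If $V$ is the interior of a compact smooth $5$-manifold built from handles of index at most $2$, and $N$ is closed and smooth, then the connectivity of $\Emb(V,N)\to T_k\Emb(V,N)$ tends to infinity with $k$.
\item\label{E4} There is a pullback of towers of categories, compatible with gluing,
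\[\begin{tikzcd}[row sep=0.45cm]
\cC_\bullet(P)\rar\dar&\cC^p_\bullet(P)\dar\\
(\cS_{/\BTop(5)})_{P/}\rar&(\cS_{/A_\bullet})_{P/}.
\end{tikzcd}\]
The left functor sends $E_W$ to the classifying map of the tangent bundle of $W$, and the bottom one is composition with $\BTop(5)\to A_\bullet$.
\item\label{E5} The space $T_k\Emb^p_\partial(D^5,D^5)$ is contractible for every $k$.
\end{enumerate}
Fact \ref{E1} is the Yoneda lemma, since $E_W$ is then the free module on a representable presheaf. Fact \ref{E2} is descent for Weiss $k$-covers: any $k$ points of $W$ miss one of the $C_j$. Fact \ref{E3} is \cite[Theorem 6.3, Remark 6.11]{KKop}, the topological form of the estimates of \cite{GW,GK}. Fact \ref{E4} is \cite[Section 5.7]{KKop}. Fact \ref{E5} is the particle case of the delooping theorem (Theorem 5.32 loc.\,cit.), an analogue of the Alexander trick of Boavida de Brito and Weiss \cite{BW}.

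For a compact $5$-manifold $N$ we abbreviate
\[
H(N):=\Homeo_\partial(N),\qquad T_k(N):=\Aut_{\cC_k(\partial N)}(E_N),\qquad\St_k(N):=T_k(N)/H(N).
\]
The last space, the fibre of $\oB H(N)\to\oB T_k(N)$, is a truncated topological version of the $\mathcal{D}\mathrm{isc}$-structure space of \cite{KKDisc}. By gluing, all three are functorial for inclusions of codimension zero.

\subsection{Changing the tangent bundle}\label{sec:mu}
Let $\Phi_k$ be the fibre of $\BTop(5)\to A_k$ and put $F_k:=\tau_{\ge4}\Phi_k$. Suppose that $N$ is compact and framed. By \ref{E4}, the fibre of $\cC_k(\partial N)\to\cC^p_k(\partial N)$ through $E_N$ is the space $\Map_\partial(N,\Phi_k)$ of maps sending $\partial N$ to the basepoint, with $E_N$ corresponding to the constant map. Restricting to $F_k$, we get a map of towers
\[
\mu\colon\Map_\partial(N,F_\bullet)_0\lra\oB T_\bullet(N),
\]
which is natural for framed inclusions of codimension zero. It has the following properties.
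\begin{enumerate}[label=(\alph*)]
\item\label{mu-a} For closed $N$, the image of $\mu$ under the left functor in \ref{E4} is the trivial fibration with fibre $N$, equipped with the Euclidean bundle given by evaluation, $\Map(N,F_k)_0\times N\to F_k\to\BTop(5)$. This holds by construction.
\item\label{mu-b} For closed $N$ and open $V\subset N$, the composition $\Omega\Map(N,F_k)\to T_k(N)\to T_k\Emb(V,N)$ factors through $\Omega\Map(V,F_k)$. Indeed, by \ref{E4} the fibre of $T_k\Emb(V,N)\to T_k\Emb^p(V,N)$ over the inclusion is $\Omega\Map(V,\Phi_k)$, naturally in $V$.
\item\label{mu-c} For $N=D^5$, the maps $\Omega\Map_\partial(D^5,F_k)\to T_k(D^5)\to\St_k(D^5)$ are equivalences. For the first, combine \ref{E4} and \ref{E5} with $\Omega^6F_k\simeq\Omega^6\Phi_k$. For the second, $H(D^5)$ is contractible by the Alexander trick.
\end{enumerate}

\subsection{The space $F$}\label{sec:F}
By the long exact sequence of homotopy groups, $(F_k)_\Q$ is the $3$-connected cover of the fibre of $\BSTop(5)_\Q\to\BAut^\id_{\le k}(E_5)_\Q$. Passing to $3$-connected covers is a right adjoint, so
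\[
F\simeq\tau_{\ge4}\widehat F\qquad\text{for}\quad\widehat F:=\textstyle\lim_k(F_k)_\Q,
\]
compatibly with the maps to $\BSTop(5)_\Q$. By the Milnor sequence, $\widehat F$ is $2$-connected and its homotopy groups are rational vector spaces. We do not assume that they are finite-dimensional.

\begin{lem}\label{lem:nonzero}
The Hirzebruch class $\cL_i\in\oH^{4i}(\BSTop)$ pulls back nontrivially to $F$ for every $i\ge1$.
\end{lem}

\begin{proof}
Let $E_{5,\Q}$ be the rationalised operad. By \cite[Corollary 3.10]{KK}, the composition
\[
\BSTop(3)\lra\BSTop(5)\lra\BAut^\id(E_5)\lra\BAut^\id(E_{5,\Q})
\]
is nullhomotopic. The map of towers $\BAut^\id_{\le\bullet}(E_5)\to\BAut^\id_{\le\bullet}(E_{5,\Q})$ is a levelwise rational equivalence by \cite[Theorems 7.9--7.10]{KKDisc} (see \cite[Section 5.2.2]{KK}). Thus $\BSO(3)_\Q\to\lim_k\BAut^\id_{\le k}(E_5)_\Q$ is nullhomotopic. As $\BSO(3)_\Q\simeq K(\Q,4)$ is $3$-connected, its map to $\BSTop(5)_\Q$ lifts to $F$. On $\BSO(3)$ the total Hirzebruch class is $\sqrt{p_1}/\tanh\sqrt{p_1}$. Its term of degree $4i$ is $2^{2i}B_{2i}\,p_1^i/(2i)!$, and the Bernoulli number $B_{2i}$ is nonzero.
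\end{proof}

\section{The tower of structure spaces of $S^2\times S^3$}\label{sec:structure-spaces}

In this section we compare the towers $\St_\bullet(D^5)$ and $\St_\bullet(S^2\times S^3)$. A statement about their limits would not suffice, because rationalisation does not commute with limits of towers.

\subsection{Isotopy extension for towers}
Fix a closed smooth $5$-manifold $N=V\cup_PW$, decomposed into compact smooth submanifolds with common boundary $P$, such that \emph{$V$ is built from handles of index at most $2$}. Let $V^+$ be the union of $V$ with an open collar of $P$ in $W$. The following is a version for towers of the isotopy extension theorem for embedding calculus \cite{KnK,KKop}. We prove it by the handle induction of \cite{GW}.

\begin{prop}\label{prop:isotopy}
Gluing on $V$ induces a pro-equivalence
\[
T_\bullet\Emb_\partial(W,W)\lra\fib_\inc\big(T_\bullet\Emb(N,N)\to T_\bullet\Emb(V^+,N)\big).
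\]
\end{prop}

\begin{proof}
Gluing $V$ to the initial object of $\cM(P)$ yields $V^+$. So for any $O\in\cM(P)$ there is a map of towers
\[
g(O)\colon T_\bullet\Emb_\partial(O,W)\lra\fib_\inc\big(T_\bullet\Emb(V\cup O,N)\to T_\bullet\Emb(V^+,N)\big),
\]
natural in $O$. Say that $O$ has \emph{index at most $q$} if, up to isotopy equivalence, it arises from $P\times[0,1]$ by attaching finitely many handles of index at most $q$ away from $P\times\{0\}$, and then deleting all of the boundary except $P\times\{0\}$. We show by induction on $q$ that $g(O)$ is a pro-equivalence for such $O$. This suffices, since $W$ has index at most $5$.

For $q=0$, the manifold $O$ is a collar together with finitely many open discs. The map
\[
\Emb_\partial(O,W)\lra\fib_\inc\big(\Emb(V\cup O,N)\to\Emb(V^+,N)\big)
\]
is an equivalence by the parametrised isotopy extension theorem \cite{EK}. It maps to $g(O)$ by pro-equivalences: on sources by \ref{E1}, and on targets by \ref{E3} applied to $V\cup O$ and $V^+$.

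For $q\ge1$, arrange that the $q$-handles are attached last and disjointly. Choose distinct interior points $x_0,x_1,\ldots\in D^q$, and let $C_j\subset O$ be the union of the cocores $\{x_j\}\times D^{5-q}$ over all $q$-handles. For a finite nonempty set $J$, removing $C_J$ replaces each $q$-handle by $|J|-1$ handles of index $q-1$, up to isotopy equivalence. Hence $O\setminus C_J$ has index at most $q-1$. Consider
\[
g_{k,m}:=\textstyle\lim_{\varnothing\ne J\subseteq\{0,\dots,m\}}g(O\setminus C_J)_k.
\]
By induction and Lemma \ref{lem:towers} (i), $g_{\bullet,m}$ is a pro-equivalence for each $m$. By \ref{E2}, applied to $O$ and to $V\cup O$, the restriction $g(O)_k\to g_{k,k}$ is an equivalence on sources and on targets. Now apply Lemma \ref{lem:towers} (ii).
\end{proof}

Let $\St_k(N)^V\subset\St_k(N)$ be the union of the components represented by those elements of $T_k(N)$ that fix $[\inc]\in\pi_0T_k\Emb(V^+,N)$. These spaces form a subtower.

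\begin{cor}\label{cor:isotopy}
The map $\St_\bullet(W)\to\St_\bullet(N)^V$ is a pro-$\pi_*$-isomorphism.
\end{cor}

\begin{proof}
The target in Proposition \ref{prop:isotopy} is the monoid of endomorphisms of $E_N$ under $E_{V^+}$, and the map is multiplicative. Let $T'_k$ be the group of units of this monoid. A pro-bijection of towers of discrete monoids restricts to a pro-bijection on units: a unit and its inverse lift to a lower stage, and the lifts become inverse to each other further down. Thus $T_\bullet(W)\to T'_\bullet$ is a pro-$\pi_*$-isomorphism. The same follows for $\St_\bullet(W)\to T'_\bullet/H(W)$. On $\pi_0$ one passes to cosets of the image of the fixed group $\pi_0H(W)$, and in higher degrees one uses the five lemma for towers of groups \cite[III.2]{BK}.

It remains to show that the connectivity of $T'_k/H(W)\to\St_k(N)^V$ tends to infinity. This map is $T'_k$-equivariant and, by definition of its target, surjective on components. So all its fibres are equivalent to the one over the basepoint. That fibre is the total fibre of the square
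\[\begin{tikzcd}[row sep=0.45cm]
\oB H(W)\rar\dar&\oB H(N)\dar\\
\oB T'_k\rar&\oB T_k(N),
\end{tikzcd}\]
so it is also the fibre over the basepoint of $H(N)/H(W)\to T_k(N)/T'_k$. By isotopy extension, the source of this map is a union of components of $\Emb(V^+,N)$. By definition of $T'_k$, the target is a union of components of $T_k\Emb(V^+,N)$. The fibre in question is therefore a nonempty union of components of the fibre of $\Emb(V^+,N)\to T_k\Emb(V^+,N)$ over the inclusion, and the claim follows from \ref{E3}.
\end{proof}

\subsection{Comparison with the disc}
From now on we put
\[
X:=S^2\times S^3=V\cup W,\qquad V:=S^2\times D^3_-,\qquad W:=S^2\times D^3_+,
\]
where $D^3_\pm\subset S^3$ are the hemispheres. We fix a smooth $5$-disc $D$ in the interior of $W$.

\begin{thm}\label{thm:two-type}
The map $\St_\bullet(D)\to\St_\bullet(X)^V$ is a pro-$\pi_*$-isomorphism.
\end{thm}

\begin{proof}
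By Corollary \ref{cor:isotopy} for $X=V\cup W$, it is enough to prove that $\St_\bullet(D)\to\St_\bullet(W)$ is a pro-$\pi_*$-isomorphism. For this we embed $W$ in the sphere, $S^5=U\cup W$ with $U=D^3\times S^2$. We also have $S^5=D'\cup D$ for a disc $D'\supset U$. Both $U$ and $D'$ are built from handles of index at most $2$.

By \ref{E1} and the stable homeomorphism theorem, $\pi_0T_k\Emb(\R^5,S^5)$ has two elements, which are interchanged by a reflection. So any element of $T_k(S^5)$ fixes the class of the inclusion of $D'$, possibly after precomposing with a reflection. It then also fixes the class of the inclusion of $U$. This shows
\[
\St_k(S^5)^{D'}=\St_k(S^5)^U=\St_k(S^5).
\]
By Corollary \ref{cor:isotopy}, both the second map and the composition in $\St_\bullet(D)\to\St_\bullet(W)\to\St_\bullet(S^5)$ are pro-$\pi_*$-isomorphisms. Hence so is the first map.
\end{proof}

\section{Realising maps to $F$ by manifold bundles}\label{sec:realisation}

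Fix a framing of the parallelisable manifold $X$, and put $X^\circ:=X\setminus\mathrm{int}(D)\simeq S^2\vee S^3$. This section proves the following extension property, which is all the geometry that we need about $F$.

\begin{thm}\label{thm:extension}
Let $Y$ be a closed connected oriented smooth manifold. Every map $g\colon Y\times X^\circ\to F$ extends, up to homotopy, to a map $\bar g\colon Y\times X\to F$. If $\dim(Y)+5=4i$, the extension can be chosen such that $\langle\bar g^*\cL_i,[Y\times X]\rangle=0$.
\end{thm}

\subsection{The space of realisations}
Using the map $\mu$ of Section \ref{sec:mu}, we define $R_k$ to be the basepoint component of the pullback
\[
\Map(X,F_k)_0\times_{\oB T_k(X)}\oB H(X).
\]
Note that $\Map(X^\circ,F_k)$ is connected, as $F_k$ is $3$-connected.

\begin{prop}\label{prop:realisation}
The composition $R_\bullet\to\Map(X,F_\bullet)_0\to\Map(X^\circ,F_\bullet)$ is a pro-$\pi_*$-isomorphism.
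\end{prop}

\begin{proof}
Both sides are connected, so we consider $\pi_i$ for $i\ge1$. Restriction to $X^\circ$ gives an exact sequence
\[
\pi_i\Map_\partial(D,F_k)\xrightarrow{\ j\ }\pi_i\Map(X,F_k)\xrightarrow{\ r\ }\pi_i\Map(X^\circ,F_k)\lra0.
\]
Here $r$ is onto because the attaching map of the top cell of $X$ becomes null after one suspension. The definition of $R_k$ gives a second exact sequence
\[
\pi_{i+1}\Map(X,F_k)\xrightarrow{q}\pi_i\St_k(X)\to\pi_iR_k\to\pi_i\Map(X,F_k)\xrightarrow{q}\pi_{i-1}\St_k(X).
\]
The map $q$ is induced by $\Omega\mu$ and $T_k(X)\to\St_k(X)$. In particular, also for $i=1$, we have $q(a)=q(b)$ if and only if $a^{-1}b$ comes from $\pi_iR_k$.

The map $q$ takes values in $\pi_{i-1}\St_k(X)^V$. This is only a condition for $i=1$, where it follows from property \ref{mu-b}: as $V^+\simeq S^2$ and $F_k$ is $3$-connected, $\pi_1\Map(V^+,F_k)=0$. By the naturality of $\mu$, property \ref{mu-c} and Theorem \ref{thm:two-type}, the composition
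\begin{equation}\label{equ:qj}
qj\colon\pi_i\Map_\partial(D,F_\bullet)\lra\pi_{i-1}\St_\bullet(X)^V
\end{equation}
is a pro-bijection for every $i\ge1$. The rest is a diagram chase, in which we keep the name of an element when moving it down a tower.

\emph{Surjectivity.} Given $k$, choose $k'$ as in the definition of a pro-bijection for \eqref{equ:qj}. Any $x\in\pi_i\Map(X^\circ,F_{k'})$ has the form $r(\bar x)$. At stage $k$ we have $q(\bar x)=qj(a)$ for some $a$. Then $j(a)^{-1}\bar x$ comes from $\pi_iR_k$, and it restricts to $x$.

\emph{Injectivity.} Given $k$, use \eqref{equ:qj} in degree $i+1$ to choose $k'\ge k$ such that the image of $\pi_i\St_{k'}(X)$ at stage $k$ lies in the image of $q$. Then use \eqref{equ:qj} in degree $i$ to choose $k''\ge k'$ such that every $a$ at stage $k''$ with trivial $qj(a)$ is trivial at stage $k'$. Suppose that $y\in\pi_iR_{k''}$ has trivial image in $\pi_i\Map(X^\circ,F_{k''})$. Its image in $\pi_i\Map(X,F_{k''})$ is then of the form $j(a)$, and $qj(a)$ is trivial by exactness. So $a$ is trivial at stage $k'$, and $y$ comes from $\pi_i\St_{k'}(X)$ at that stage. By the choice of $k'$ and exactness, $y$ is trivial at stage $k$.
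\end{proof}

\subsection{The signature}
For $i\ge2$, let $\kappa_i\in\oH^{4i-5}(\Map(X,\BSTop)_0)$ be the class obtained by pulling back $\cL_i$ along the evaluation map and taking the slant product with $[X]$.

\begin{lem}\label{lem:signature}
The class $\kappa_i$ pulls back to zero along $R_k\to\Map(X,F_k)_0\to\Map(X,\BSTop)_0$.
\end{lem}

\begin{proof}
Rational homology is spanned by maps from closed stably parallelisable smooth manifolds, so consider such a map $Z\to R_k$ with $\dim(Z)=4i-5$. Its composition to $\oB H(X)$ classifies a topological $X$-bundle $Q\to Z$. By property \ref{mu-a}, there is a fibre homotopy equivalence $Q\simeq Z\times X$ under which the vertical tangent bundle $T_vQ$ corresponds to the adjoint of $Z\to\Map(X,F_k)_0$. The tangent bundle of the closed manifold $Q$ is stably isomorphic to $T_vQ$. The signature theorem, which holds for topological manifolds, thus gives
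\[
\pm\langle\kappa_i,[Z]\rangle=\langle\cL_i(T_vQ),[Q]\rangle=\mathrm{sign}(Q)=\mathrm{sign}(Z\times S^2\times S^3)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
We rationalise the maps in Proposition \ref{prop:realisation} and take limits. By Section \ref{sec:rat} and Lemma \ref{lem:towers} (iii), this yields maps
\[
\textstyle\lim_k(R_k)_\Q\lra\Map(X,\widehat F)\lra\Map(X^\circ,\widehat F)
\]
whose composition is an equivalence. Lift the adjoint of $g$ to $\lim_k(R_k)_\Q$. This gives an extension $Y\times X\to\widehat F$ of $g$. The pair $(Y\times X,Y\times X^\circ)$ only has relative cells of dimension at least $5$, so the extension lifts along the $3$-connected cover $F\to\widehat F$, relative to $g$. We take $\bar g$ to be this lift.

By construction, the map $Y\to\Map(X,\BSTop_\Q)_0\simeq(\Map(X,\BSTop)_0)_\Q$ induced by $\bar g$ factors through $(R_1)_\Q$. Represent $\kappa_i$ by a map to $K(\Q,4i-5)$. Its composition with $R_1\to\Map(X,\BSTop)_0$ is nullhomotopic by Lemma \ref{lem:signature}, hence so is the rationalisation of this composition. Therefore $\kappa_i$ vanishes on $Y$, which is the second claim.
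\end{proof}

\section{The proof of the structure theorem}\label{sec:linearity}

\subsection{Detecting nonlinear classes}
The next lemma uses the cup product of $S^2\times S^3$ to detect the term of lowest order in a polynomial, regardless of what happens on the top cell.

\begin{lem}\label{lem:nonlinear}
Let $K=\prod_{j\ge4}K(\pi_j,j)$ for rational vector spaces $\pi_j$ of arbitrary dimension. Let $f\in\oH^n(K)$ be a nonzero class of positive degree that evaluates trivially on $\pi_n(K)$. Then there are a product $Y$ of spheres of positive dimensions, with $\dim(Y)=n-5$, and a map $g\colon Y\times X^\circ\to K$, such that
\[
\langle\bar g^*f,[Y\times X]\rangle\ne0
\]
for every map $\bar g\colon Y\times X\to K$ whose restriction to $Y\times X^\circ$ is homotopic to $g$.
\end{lem}

\begin{proof}
With the Pontryagin product, $\oH_*(K;\Q)$ is the free graded-commutative algebra $\Sym(\pi)$ on $\pi=\bigoplus_j\pi_j$, and $f$ is a linear functional on its part of degree $n$. Let $r$ be minimal such that $f$ is nonzero on $\Sym^r(\pi)$. By assumption $r\ge2$. Choose $x_l\in\pi_{a_l}$ for $1\le l\le r$ with $\sum a_l=n$ and $f(x_1\cdots x_r)\ne0$. As all $a_l\ge4$, we can put
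\[
Y:=S^{a_1-2}\times S^{a_2-3}\times S^{a_3}\times\dots\times S^{a_r}.
\]
The collapse maps $S^{a_1-2}\times S^2\to S^{a_1}$ and $S^{a_2-3}\times S^3\to S^{a_2}$ give a map $Y\times X\to\prod_lS^{a_l}$ of degree $\pm1$. Let $\bar g_0$ be its composition with the sum of the maps $x_l\colon S^{a_l}\to K$, and let $g$ be the restriction of $\bar g_0$ to $Y\times X^\circ$. Then
\[
\langle\bar g_0^*f,[Y\times X]\rangle=\pm f(x_1\cdots x_r)\ne0.
\]
It remains to show that $\bar g^*f=\bar g_0^*f$ for any $\bar g$ as in the statement.

Maps from a finite complex to $K$ are cohomology classes with coefficients in $\pi$. We may thus replace $\pi$ by a finite-dimensional graded subspace that contains the $x_l$ and the coefficients of $\bar g$. Then $f$ is a polynomial in the linear classes $\lambda\in\pi^\vee$, all of whose monomials have length at least $r$.

Let $u\in\oH^2(X)$ and $v\in\oH^3(X)$ be the generators, and let $t_l\in\oH^{a_l}(Y\times X)$ be the pullback of the fundamental class of $S^{a_l}$. As $t_1$ is a multiple of $u$ and $t_2$ is a multiple of $v$, we have
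\begin{equation}\label{equ:relations}
uv\cdot t_1=uv\cdot t_2=0,\qquad(uv)^2=0,\qquad t_l^2=0\quad\text{for all }l.
\end{equation}
Each $\bar g_0^*\lambda$ is a linear combination of the $t_l$. The difference $\bar g^*\lambda-\bar g_0^*\lambda$ vanishes on $Y\times X^\circ$, so it is a multiple of $uv$. Expanding the monomials of $f$ and using $(uv)^2=0$, we find that $\bar g^*f-\bar g_0^*f$ is a sum of multiples of products $uv\cdot t_{l_1}\cdots t_{l_s}$ with $s\ge r-1$. By \eqref{equ:relations}, such a product can only be nonzero if $l_1,\dots,l_s$ are distinct elements of $\{3,\dots,r\}$. This set has only $r-2$ elements, so all the products vanish.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:structure} and \ref{thm:section}}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We first show by induction that all $k$-invariants of $F$ vanish. Assume that $K=\tau_{\le n-1}F$ is a product of Eilenberg--MacLane spaces, which is trivially true for $n=4$. Suppose that the $k$-invariant in $\oH^{n+1}(K;\pi_nF)$ is nonzero. Composing it with a suitable linear functional on $\pi_nF$ gives a nonzero class $f\in\oH^{n+1}(K)$ that pulls back to zero on $F$.

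Since $\pi_{n+1}K=0$, Lemma \ref{lem:nonlinear} applies to $f$. It provides a map $g\colon Y\times X^\circ\to K$ with $\dim(Y)=n-4$. The space $Y\times X^\circ$ is equivalent to a complex of dimension $n-1$, so $g$ lifts to $F$. By Theorem \ref{thm:extension}, the lift extends to a map $Y\times X\to F$. The class $f$ vanishes on the resulting map $Y\times X\to K$, which contradicts Lemma \ref{lem:nonlinear}. This completes the induction and shows $F\simeq\prod_{n\ge4}K(\pi_nF,n)$.

We can now apply Lemma \ref{lem:nonlinear} to $K=F$. The class $\cL_i\in\oH^{4i}(F)$ is nonzero by Lemma \ref{lem:nonzero}. If it evaluated trivially on $\pi_{4i}F$, there would be a map $g\colon Y\times X^\circ\to F$ with $\dim(Y)=4i-5$, all of whose extensions $\bar g$ satisfy $\langle\bar g^*\cL_i,[Y\times X]\rangle\ne0$. This contradicts the second part of Theorem \ref{thm:extension}. Hence $\pi_{4i}F\to\pi_{4i}\BSTop_\Q\cong\Q$ is nonzero, and so surjective, for every $i\ge1$. The other homotopy groups of $\BSTop_\Q$ vanish.
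\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:section}]
By Theorem \ref{thm:structure}, we can choose elements $x_i\in\pi_{4i}F$ with nonzero image in $\pi_{4i}\BSTop_\Q$, and they extend to a map $\prod_iK(\Q,4i)\to F$. For $d\ge5$, the composition
\[
\textstyle\prod_{i\ge1}K(\Q,4i)\lra F\lra\BSTop(5)_\Q\lra\BSTop(d)_\Q\lra\BSTop_\Q
\]
is an isomorphism on homotopy groups. Its inverse, followed by the first three maps, is a section.
\end{proof}

\section{Applications}

\subsection{Realising Pontryagin classes}

\begin{proof}[Proof of Corollary \ref{cor:bundles}]
Put $K=\prod_{4\le4i\le m}K(\Z,4i)$ and let $\psi_n\colon K\to K$ be multiplication by $n$. Theorem \ref{thm:section} gives a map $\sigma\colon K\to\BSTop(5)_\Q$ that pulls back $p_i$ to the $i$th fundamental class for all $4i\le m$. It suffices to find an $n$ for which $\sigma\psi_n$ lifts through the first $m$ stages of the Moore--Postnikov tower of $\BSTop(5)\to\BSTop(5)_\Q$. Indeed, on a complex $Z$ of dimension at most $m$ there are no further obstructions, so $\sigma\psi_n\circ(c_i)_i\colon Z\to\BSTop(5)_\Q$ then lifts to a bundle as required.

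This tower consists of principal fibrations, and each obstruction lies in a group $\oH^j(K;T)$ with $j>0$ and $T$ a torsion abelian group. As $K$ has finite type, the obstruction comes from a finite subgroup of $T$. For a prime $p$, the reduced mod $p$ cohomology of $K$ is generated by the fundamental classes under products and Steenrod operations, so it is annihilated by $\psi_p^*$. By induction on the order of the finite subgroup, each obstruction is annihilated by some $\psi_{n'}^*$. We treat the $m$ stages in turn and let $n$ be the product of these integers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:discs}]
Morlet's equivalence identifies $\pi_{4i-6}\BDiff_\partial(D^5)$ with $\pi_{4i-1}(\Top(5)/\mathrm{O}(5))$. On the image of $x\in\pi_{4i}\BSTop(5)_\Q$ under the connecting map, a transgressed class takes the same value, up to sign, as the original class takes on $x$. By Theorem \ref{thm:structure} we can choose $x$ to come from $F$ and to satisfy $p_i(x)\ne0$. This proves the claim for $i\ge3$. For $i=2$ we also need $E(x)=0$. This holds because the underlying spherical fibration of an $\R^5$-bundle is given by the action on the space $E_5(2)\simeq S^4$ of binary operations, so $E$ is pulled back from $\BAut^\id_{\le2}(E_5)$.
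\end{proof}

\subsection{The Burghelea--Lashof splitting}

\begin{proof}[Proof of Theorem \ref{thm:splitting}]
Let $\frac12\partial M\subset\partial M$ be the complement of an open disc, and let $T^sM\colon M\to\BSTop_\Q$ be the rationalised stable tangent bundle. We use the reduction made in the first two paragraphs of the proof of \cite[Theorem 6.10]{KK}, which rests on the pullback decomposition (Theorem F loc.\,cit.) and on surgery theory. It says that the map in the statement has a section provided the following holds: the rationalised tangent bundle $M\to\BSTop(d)_\Q$ has a lift $\ell\colon M\to\BSTop(d-2)_\Q$ for which the stabilisation map
\begin{equation}\label{equ:reduction}
\Map_{\frac12\partial}\big(M,\BSTop(d-2)_\Q\big)_\ell\lra\Map_{\frac12\partial}\big(M,\BSTop_\Q\big)_{T^sM}
\end{equation}
has a section. Here the subscripts denote the components of $\ell$ and $T^sM$ in the spaces of maps that agree with them on $\frac12\partial M$. This reduction is valid for $d\ge7$; the bound $d\ge8$ in loc.\,cit.\ enters only afterwards, through Corollary B there.

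Since $d-2\ge5$, Theorem \ref{thm:section} provides a section $\sigma\colon\BSTop_\Q\to\BSTop(d-2)_\Q$. Put $\ell:=\sigma\circ T^sM$. The map $\BSTop(d)\to\BSTop$ is $d$-connected \cite[V.5]{KS}, and $M$ is equivalent to a complex of dimension less than $d$ because it is connected with nonempty boundary. So maps $M\to\BSTop(d)_\Q$ are determined up to homotopy by their stabilisations, and $\ell$ is a lift of the rationalised tangent bundle. Postcomposition with $\sigma$ is a section of \eqref{equ:reduction}.
\end{proof}

\end{document}
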